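\documentclass{amsart}
\usepackage{amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\sgn}{sgn}

\title[A classification of static toric Ricci-flat metrics]{A classification of complete static toric Ricci-flat metrics in dimension 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify the complete Ricci-flat 4-manifolds that have two commuting Killing fields, one of them static. Nothing is assumed about curvature decay, volume growth or topology, and the second Betti number may be infinite. Up to covering, such a manifold is flat, Schwarzschild, or one of the periodic metrics of Myers and Korotkin--Nicolai. In Lorentzian terms, infinitely many coaxial static black holes with a common temperature are in equilibrium only if they are identical and equally spaced. Liouville theorems reduce the metric to a chain of points on a line, critical for an energy whose interactions alternate in sign. We prove that this energy is convex, and then that all of its critical chains are periodic.
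\end{abstract}

\maketitle

\section{Introduction}

A Killing field is called {\it static} if its orthogonal distribution is integrable. A Ricci-flat 4-manifold with a static Killing field, and a second Killing field that commutes with it, belongs to the class of metrics studied by Weyl \cite{Weyl}. This paper determines all the complete metrics in this class, with no condition at infinity and no condition on the topology.

Weyl's metrics have the form
\begin{equation}\label{EqWeyl}
g=e^{2U}d\tau^2+\rho^2e^{-2U}d\theta^2+e^{2\nu}(d\rho^2+dz^2),
\end{equation}
where $U(\rho,z)$ is an axisymmetric harmonic function on $\R^3$ and $\nu$ is found from $U$ by quadrature. Given a locally finite union $B$ of closed intervals on the $z$-axis, one may take
\begin{equation}\label{EqP}
2U=c-P,\qquad P(\rho,z)=\int_B\left(\frac{1}{\sqrt{\rho^2+(z-y)^2}}-\frac1{\sqrt{1+y^2}}\right)dy .
\end{equation}
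The metric usually has conical singularities along the axis. Three choices of $B$ are known to give smooth complete metrics. A half-line gives flat $\R^4$, and a bounded interval gives the Riemannian Schwarzschild metric. The periodic set
\begin{equation}\label{EqMKN}
B=\bigcup_{j\in\Z}\,[\,jL,\;(j+\alpha)L\,],\qquad L>0,\quad 0<\alpha<1,
\end{equation}
gives the {\it Myers--Korotkin--Nicolai} (MKN) metrics \cite{My} \cite{KN}. Khuri, Reiris, Weinstein and Yamada \cite{KWY} \cite{KRWY} showed that these are complete Ricci-flat manifolds of infinite topological type and generic holonomy. In all of these constructions periodicity is imposed from the start, so that symmetry removes the singularities. The question we answer is whether anything else is possible.

The existing classifications all involve a finiteness condition. Israel \cite{Is} and Bunting--Masood-ul-Alam \cite{BM} assume asymptotic flatness. Reiris and Peraza \cite{RP} classify axisymmetric static black holes with no asymptotic assumption, but with a compact horizon, and there periodicity comes from a covering group. On the Riemannian side, Ozuch \cite{Oz} proved that a complete Ricci-flat 4-manifold has finite energy exactly when $b_2<\infty$. Toric metrics of finite energy are studied by Li and Sun \cite{LS1} \cite{LS2}, and Chen and Dong \cite{CD} classify the toric Ricci-flat metrics on $\R^4$. Static toric Ricci-flat metrics also occur as blow-up limits in the work of Broder and Lafuente \cite{BL}. When $b_2=\infty$, the classifications we know of assume special holonomy. The hyperk\"ahler examples of Anderson, Kronheimer and LeBrun \cite{AKL} have infinitely many free parameters. We show that in the static case there is just one, apart from scale.

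Our problem reduces to one about sequences of real numbers. Throughout, $\e_i=(-1)^i$.

\smallskip
{\bf Definition 1.} A {\it chain} is a strictly increasing sequence $(z_i)_{i\in\Z}$ with $z_i\to\pm\infty$ as $i\to\pm\infty$. Its {\it rods} are the intervals $I_j=[z_j,z_{j+1}]$, of length $\ell_j$. A rod is {\it black} if $j$ is even and {\it white} if $j$ is odd. The union of the black rods is $B$.

\smallskip
{\bf Definition 2.} For $p\le i\le q$ put
\begin{equation}\label{EqS}
S_i^{p,q}=\sum_{p\le k\le q,\ k\ne i}\e_k\sgn(i-k)\log|z_i-z_k| .
\end{equation}
The chain is {\it balanced} if, for all $i$ and $j$, $S_i^{p,q}-S_j^{p,q}\to0$ as $p\to-\infty$ and $q\to\infty$.

\subsection{Statement of hypotheses}

We consider quadruples $(M^4,g,X,Y)$ with the following properties.
\begin{itemize}
\item[A)] (Completeness) $(M^4,g)$ is connected, complete and Ricci-flat.
\item[B)] (Symmetry) $X$ and $Y$ are commuting Killing fields, linearly independent over $\R$.
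\item[C)] (Static condition) $X^\flat\wedge dX^\flat=0$.
\end{itemize}
Condition (B) does not require closed orbits or fixed points. Both turn out to be automatic when $g$ is not flat, which explains the word ``toric'' in our title. Condition (C) cannot be dropped; see \S\ref{SubsecSharp}.

\subsection{Statement of results}

\begin{theorem}[The classification, {\it cf.} \S\ref{SubsecProofs}]\label{ThmMain}
Assume $(M^4,g,X,Y)$ satisfies (A)--(C). Then the universal cover of $(M^4,g)$ is isometric to
\begin{itemize}
\item[{\it i})] flat $\R^4$,
\item[{\it ii})] a Riemannian Schwarzschild metric on $\R^2\times S^2$, or
\item[{\it iii})] the MKN metric of (\ref{EqMKN}), for some $L>0$ and $\alpha\in(0,1)$.
\end{itemize}
\end{theorem}

This is also a black hole uniqueness theorem. By a {\it static vacuum exterior} we mean a connected, metrically complete 3-manifold $(N,g_N)$ with nonempty boundary, together with a function $V$ that is positive in the interior, vanishes on $\partial N$, and satisfies $V\,\mathrm{Ric}=\nabla^2V$ and $\triangle V=0$. The components of $\partial N$ are the horizons. On each of them $|\nabla V|$ is a positive constant, the {\it surface gravity}, which is proportional to the temperature.

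\begin{corollary}[Black holes at a common temperature, {\it cf.} \S\ref{SubsecProofs}]\label{CorBH}
Assume a static vacuum exterior has a nonzero Killing field preserving $V$, and that all its horizons have the same surface gravity. There may be infinitely many horizons, and they need not be compact. Then its universal cover is a flat half-space, a Schwarzschild exterior, the double Wick rotation of a Schwarzschild exterior, or an MKN array of identical, equally spaced black holes.
\end{corollary}

The proof has a geometric half and a discrete half. The geometric half is the following.

\begin{proposition}[Reduction to a chain, {\it cf.} \S\ref{SubsecBalance}]\label{PropRed}
Assume $M$ is simply connected and satisfies (A)--(C). Then either $g$ is flat, or $g$ is Schwarzschild, or $g$ is given by (\ref{EqWeyl}) and (\ref{EqP}) with $B$ the black set of a balanced chain. The chain determines $g$.
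\end{proposition}

The discrete half contains the main difficulty.

\begin{theorem}[Liouville theorem for chains, {\it cf.} Section \ref{SecClass}]\label{ThmChain}
If a chain is balanced, then $z_{i+2}-z_i$ is independent of $i$.
\end{theorem}

No bound on the rod lengths is assumed, from above or from below.

\subsection{Interpretation of the balance condition}\label{SubsecInterp}

If $z_i$ is an endpoint of the black rod $I$, then up to a divergent constant $S_i$ equals
\[
\log|I|+\int_{B\setminus I}\frac{dy}{|z_i-y|}.
\]
Equality of these numbers at the two ends of $I$ says that the other black rods exert no net Newtonian force on $I$. The common value is minus the logarithm of the surface gravity, up to a constant; see Geroch and Hartle \cite{GH}. So a balanced chain is in both mechanical and thermal equilibrium.

Theorem \ref{ThmChain} is thus a relativistic form of Benjamini's question whether identical point particles in equilibrium on a line must be equally spaced. That question was studied by Georgakopoulos and Kolountzakis \cite{GK}, and settled for the inverse-square force by Ferudun \cite{Fe}. In our problem the sizes of the bodies are unknown too, and the interactions between the $z_i$ alternate in sign, so the linearized equations have no evident maximum principle. We use convexity in its place.

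\subsection{Organization}

Section \ref{SecReduction} recalls the reduction to the orbit space, which is standard. Section \ref{SecGlobal} proves Proposition \ref{PropRed}. It makes the orbit volume into a global coordinate, subtracts an explicit solution with the right boundary behavior, and removes the difference by a Liouville theorem. Weber \cite{Web2} uses this scheme for scalar-flat K\"ahler metrics. For the global coordinate we use the Green's function argument that Chen and Dong \cite{CD} gave on $\R^4$.

The new material is in Sections \ref{SecEnergy}--\ref{SecClass}. Section \ref{SecEnergy} shows that balanced chains minimize a convex energy. Section \ref{SecBounds} deduces two-sided bounds on the rod lengths. Section \ref{SecClass} compares a chain with its shift and completes the proofs. Section \ref{SecExamples} has examples.

\smallskip
{\bf Remark.} Our methods do not cover non-static metrics, or black holes with different temperatures. We expect the following.

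\smallskip
{\bf Conjecture.} If the stabilizers along the boundary of the orbit space of a complete, simply connected toric Ricci-flat 4-manifold form a bi-infinite periodic sequence, then the metric is periodic.

\section{The Weyl reduction}\label{SecReduction}

In this section and the next, $M$ is simply connected, satisfies (A)--(C), and is not flat. In \S\ref{SubsecOrbit} we produce a torus action and describe its orbit space. In \S\ref{SubsecEqns} we record the reduced equations and the behavior of the coordinates at the boundary. More detail on this material can be found in \cite{OR}, \cite[\S2]{LS1} and \cite[\S3]{CD}.

\subsection{The orbit space}\label{SubsecOrbit}

\begin{lemma}
The span $\mathfrak t$ of $X$ and $Y$ is the Lie algebra of a 2-torus that acts effectively and has a fixed point $o$.
\end{lemma}
\begin{proof}
Suppose $X$ and $Y$ have no common zero, and let $0\ne Z\in\mathfrak t$ vanish at $q$. Near $q$, nearest-point projection onto the zero set of $Z$ commutes with the flows of $\mathfrak t$. So an element of $\mathfrak t$ that vanishes near $q$ vanishes somewhere on that zero set, and must be a multiple of $Z$. Hence only countably many lines in $\mathfrak t$ have zeros. But a complete Ricci-flat 4-manifold with a nowhere-zero Killing field is flat, by Theorem 1.1 of \cite{Web1}. Thus there is a common zero $o$, and $\mathfrak t$ generates a maximal torus of $SO(T_oM)$.
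\end{proof}

By the slice theorem $\Sigma=M/T^2$ is a surface with corners. Its corners are the fixed points and its edges consist of the orbits with circle stabilizer. The generators of the two stabilizers at a corner form a basis of the integer lattice. Since $M$ is simply connected, so is $\Sigma$. There are no nontrivial finite stabilizers, because such an orbit is an interior cone point of $\Sigma$, and the cyclic cover branched there would induce a nontrivial covering of $M$.

\begin{lemma}\label{LemDiag}
After adding a multiple of $X$ to $Y$ and rescaling both fields, $X=\partial_\tau$ and $Y=\partial_\theta$ form a $2\pi$-periodic basis of the lattice, and over the interior of $\Sigma$
\[
g=g_\Sigma+|X|^2d\tau^2+|Y|^2d\theta^2 .
\]
The boundary $\partial\Sigma$ is a single line. Along it, edges where $X$ vanishes alternate with edges where $Y$ vanishes.
\end{lemma}
\begin{proof}
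The twist functions $*(X^\flat\wedge Y^\flat\wedge dX^\flat)$ and $*(X^\flat\wedge Y^\flat\wedge dY^\flat)$ are constant because $g$ is Ricci-flat, and they vanish at $o$. So the distribution orthogonal to the orbits is integrable, and
$g=g_\Sigma+|X|^2(d\tau+\omega\,d\theta)^2+\beta\, d\theta^2$ for functions $\omega,\beta$ on the interior of $\Sigma$. Condition (C) says $d\omega=0$. Replacing $Y$ by $Y-\omega X$ makes the two fields orthogonal everywhere. A combination of them can then vanish on an edge only if it is a multiple of $X$ or of $Y$. This gives the alternation and the normalization.

By Bochner's theorem $M$ is not compact, so each component of $\partial\Sigma$ is a line. An arc joining two different components would cut $\Sigma$ into two non-compact pieces. Then $M$ would have at least two ends, and would split off a line \cite{CG}. The other factor would be a Ricci-flat 3-manifold, so $M$ would be flat.
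\end{proof}

\subsection{The reduced equations}\label{SubsecEqns}

Put $\rho=|X||Y|$ and $U=\log|X|$. The Ricci-flat equations say that $\rho$ is harmonic on $(\Sigma,g_\Sigma)$. Let $z$ be a harmonic conjugate, chosen so that $\zeta=z+\sqrt{-1}\rho$ is holomorphic. For a function $F(\rho,z)$,
\begin{equation}\label{EqLap}
\triangle_MF=|\nabla\rho|^2\,\triangle F,\qquad \triangle=\partial_\rho^2+\rho^{-1}\partial_\rho+\partial_z^2 .
\end{equation}
Here $\triangle$ is the flat Laplacian of $\R^3$ on axisymmetric functions. Where $\zeta$ is a coordinate, $g$ has the form (\ref{EqWeyl}) with $e^{-\nu}=|\nabla\rho|=|\nabla z|$, and the remaining equations are
\begin{equation}\label{EqQuad}
\triangle U=0,\qquad (\nu+U)_\rho=\rho(U_\rho^2-U_z^2),\qquad (\nu+U)_z=2\rho\,U_\rho U_z .
\end{equation}
Differentiating these gives
\begin{equation}\label{EqNu}
\triangle\nu=-2U_z^2 .
\end{equation}

\begin{lemma}[Behavior at the boundary]\label{LemBdry}
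The function $z$ extends to a harmonic function on $M$, and is strictly monotone along $\partial\Sigma$. Near each point of an open edge, $\zeta$ is a homeomorphism onto a half-disk. At a fixed point where $z=z_i$, take normal coordinates $w=(w_1,w_2)\in\mathbb C^2$ in which $X$ rotates $w_1$ and $Y$ rotates $w_2$. Then, as $w\to0$,
\begin{equation}\label{EqNut}
|X|\sim|w_1|,\qquad |Y|\sim|w_2|,\qquad z-z_i=\pm\tfrac12(|w_1|^2-|w_2|^2)+O(|w|^4).
\end{equation}
\end{lemma}
\begin{proof}
The function $\rho=|X\wedge Y|$ is locally Lipschitz on $M$, and $|\nabla z|=|\nabla\rho|$. The set $\{\rho=0\}$ has codimension two, so $z$ extends across it as a locally Lipschitz function. It is harmonic off that set by (\ref{EqLap}), and hence everywhere.

On an edge where $X=0$ we have $|\nabla z|=|Y|>0$, and by invariance $\nabla z$ points along the edge. Also $\rho$ is a smooth positive multiple of the distance to the edge. So $\zeta$ is a local diffeomorphism there. The same holds where $Y=0$.

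At a fixed point, invariance and harmonicity show that the quadratic part of $z$ is a multiple of $|w_1|^2-|w_2|^2$, and that there are no terms of odd degree. The identity $|\nabla z|=|\nabla\rho|$ fixes the coefficient. This proves (\ref{EqNut}), and shows that $z$ stays monotone through the corner.
\end{proof}

\section{Global behavior of the coordinates and the potential}\label{SecGlobal}

Completeness enters through three standard facts about a complete non-compact manifold with $\mathrm{Ric}\ge0$. A harmonic function that is bounded below is constant \cite{Yau}. A positive harmonic function $v$ on a unit ball satisfies $|\nabla\log v|\le C$ at the center, where $C$ depends only on the dimension \cite{CY}. If a positive Green's function exists, the minimal one tends to zero at infinity \cite{LY}.

We normalize $z(o)=0$ and write $r=|\zeta|$.

\subsection{Bijectivity of $\zeta$}

\begin{proposition}[{\it cf.} \cite{CD}]\label{PropGlobal}
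The map $\zeta$ is a homeomorphism from $\Sigma$ onto the closed upper half-plane, biholomorphic on the interior. For large $r$,
\begin{equation}\label{EqNuLower}
\nu\ge-\log r-C .
\end{equation}
\end{proposition}
\begin{proof}
By Lemmas \ref{LemDiag} and \ref{LemBdry}, $r$ vanishes only at $o$, where $r\sim\frac12|w|^2$. By (\ref{EqLap}), $1/r$ is a positive harmonic function on $M\setminus\{o\}$ with a pole at $o$. So it is a multiple of the minimal Green's function plus a non-negative harmonic function on $M$, and the latter is a constant. If this constant were positive, $r$ would be bounded and $z$ would be a bounded non-constant harmonic function. Therefore $1/r\to0$ at infinity, and $\zeta$ is proper.

A proper holomorphic map between the interiors has a finite degree. The degree is one, because $\zeta$ is injective on $\partial\Sigma=\zeta^{-1}(\R)$ and is a local homeomorphism at points of open edges. This proves the first claim. The gradient estimate applied to $1/r$ gives $e^{-\nu}=|\nabla r|\le Cr$ at distance more than one from $o$.
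\end{proof}

The corners are now a discrete set of points $z_i$ on the axis. Let $B$ be the part of the axis where $X$ vanishes. We call its intervals black, and the complementary intervals white.

\subsection{The Liouville theorem for $U$}

\begin{proposition}\label{PropU}
We have $2U=c-P$ for a constant $c$, where $P$ is given by (\ref{EqP}).
\end{proposition}
\begin{proof}
The function $f=2U+P$ is harmonic on $\R^3$ minus the axis. We first check that it is locally bounded. Near an interior point of a white interval, $U$ and $P$ are both bounded. Near an interior point of a black interval, both $2U$ and $-P$ equal $2\log\rho+O(1)$. Near a corner, let $r_i$ be the Euclidean distance to it. By (\ref{EqNut}) and by direct integration, both $e^{2U}$ and $e^{-P}$ are comparable to $r_i$ on the white side of the plane $z=z_i$, and to $\rho^2/r_i$ on the black side. Hence $f$ extends to an entire harmonic function.

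The function $\nu=-\log|\nabla z|$ is locally bounded below on $\R^3$, and by (\ref{EqNu}) it is superharmonic off the axis. The axis is a polar set, so $\nu$ extends to a superharmonic function on $\R^3$ whose Riesz measure is at least $2U_z^2\,dV$. Its spherical means $\bar\nu(R)$ are non-increasing, and by (\ref{EqNuLower})
\[
\frac1{4\pi R}\int_{r<R}U_z^2\,dV\le\bar\nu(R)-\bar\nu(2R)\le C\log R
\]
for large $R$. Also $|P_z|\le2/\rho$. So the average of $|f_z|$ over $\{r<R\}$ is $O(\sqrt{\log R}/R)$, and $f_z\equiv0$ by the mean value property. Thus $f$ is a radial harmonic function on $\R^2$, and is constant.
\end{proof}

\subsection{The balance condition}\label{SubsecBalance}

Given a chain, consider the functions
\[
\psi^{p,q}(t)=\sum_{k=p}^q\e_k\sgn(t-z_k)\log|t-z_k|,\qquad \psi=\lim\big(\psi^{p,q}-S_0^{p,q}\big).
\]
The limit is taken as $p\to-\infty$ and $q\to\infty$. Its tails are alternating series with monotone terms, so they converge locally uniformly, as do their derivatives. We have $\psi'(t)=\sum_k\e_k|t-z_k|^{-1}$ away from the $z_k$. On $(z_{i-1},z_{i+1})$ write
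\begin{equation}\label{EqPsii}
\psi(t)=\e_i\sgn(t-z_i)\log|t-z_i|+\psi_i(t).
\end{equation}
Then $\psi_i$ is smooth and $\psi_i(z_i)=\lim(S_i^{p,q}-S_0^{p,q})$. So the chain is balanced exactly when $\psi_i(z_i)=0$ for every $i$.

If $p$ is even, $q$ is odd and $t\notin B$, then $\psi^{p,q}(t)=\int_{B\cap[z_p,z_q]}|t-y|^{-1}dy$. Therefore $\psi-P(0,\cdot)$ is constant on the complement of $B$.

\begin{proof}[Proof of Proposition \ref{PropRed}]
Assume $g$ is not flat. By (\ref{EqNut}), $|X|^2\sim2|t-z_i|$ as the point $t$ of the axis approaches a corner $z_i$ from the white side. So Proposition \ref{PropU} gives, for every corner,
\begin{equation}\label{EqCorner}
\lim_{t\to z_i,\ t\notin B}\big(P(0,t)+\log|t-z_i|\big)=c-\log2 .
\end{equation}
Thus $B$ determines $c$, and hence $U$. It also determines $\nu$, by (\ref{EqQuad}) and the fact that $e^{-\nu}=|X|$ on the white intervals. Since $M$ is the completion of $\{\rho>0\}$, the set $B$ determines $(M,g)$.

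Suppose one of the intervals is unbounded. Exchanging $X$ and $Y$ if necessary, we may take it to be white. If there is only one corner, $B$ is a half-line and $g$ is flat. So the adjacent black interval $I=[b,b']$ is bounded, and the rest of $B$ lies on one side of it. Subtracting (\ref{EqCorner}) at $b'$ from (\ref{EqCorner}) at $b$ gives
\[
\int_{B\setminus I}\left(\frac1{|b-y|}-\frac1{|b'-y|}\right)dy=0 .
\]
The integrand has a strict sign, so $B=I$ and $g$ is Schwarzschild.

Otherwise the corners form a chain, which we index so that $B$ is its black set. On the white side of $z_i$ the singular term in (\ref{EqPsii}) is $-\log|t-z_i|$. So (\ref{EqCorner}) says that $\psi_i(z_i)$ is independent of $i$, and the chain is balanced.
\end{proof}

\section{The energy of a chain}\label{SecEnergy}

From here to \S\ref{SubsecProofs} we deal only with chains. In \S\ref{SubsecConvex} we write the Hessian of the energy as the integral of a non-negative integer. In \S\ref{SubsecMin} we conclude that a balanced chain minimizes the energy.

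\subsection{Convexity}\label{SubsecConvex}

Let $\phi(s)=s\log s-s$, with $\phi(0)=0$. For an even integer $K>0$ and points $x_{-K}<\dots<x_K$ define
\[
E^K(x)=-\sum_{-K\le i<k\le K}\e_i\e_k\,\phi(x_k-x_i).
\]
Then $\partial E^K/\partial x_i=-\e_iS_i^{-K,K}(x)$, and the Hessian of $E^K$ is the quadratic form
\begin{equation}\label{EqQ}
Q^K_x(u)=-\sum_{-K\le i<k\le K}\e_i\e_k\frac{(u_k-u_i)^2}{x_k-x_i}.
\end{equation}
Its coefficients alternate in sign. The proof that it is non-negative combines the hypermetric inequality for cuts \cite{DL} with a Crofton-type integration over lines.

\begin{proposition}[The Hessian formula]\label{PropHess}
For $(s,y)\in\R^2$, let $m(s,y)$ be the sum of $\e_i$ over those $|i|\le K$ with $u_i-sx_i>y$. Then
\begin{equation}\label{EqCrofton}
Q^K_x(u)=\iint_{\R^2}m(m-1)\,dy\,ds .
\end{equation}
In particular $Q_x^K\ge0$, and $E^K$ is convex.
\end{proposition}
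\begin{proof}
Let $\chi_i\in\{0,1\}$ be the indicator function of $\{u_i-sx_i>y\}$. Since $\sum\e_i=1$,
\[
m(m-1)=\sum_{i,k}\e_i\e_k\left(\chi_i\chi_k-\tfrac12\chi_i-\tfrac12\chi_k\right)=-\sum_{i<k}\e_i\e_k|\chi_i-\chi_k| .
\]
Integrating $|\chi_i-\chi_k|$ in $y$ gives $|u_k-u_i-s(x_k-x_i)|$. For large $T$, integrating this over $|s|\le T$ gives
\[
T^2(x_k-x_i)+\frac{(u_k-u_i)^2}{x_k-x_i}.
\]
The terms in $T^2$ cancel, because
\[
\sum_{i<k}\e_i\e_k(x_k-x_i)=\sum_j(x_{j+1}-x_j)\Big(\sum_{i\le j}\e_i\Big)\Big(\sum_{k>j}\e_k\Big)
\]
and for each $j$ one of the two inner sums is zero. Letting $T\to\infty$ proves (\ref{EqCrofton}). The integrand is non-negative because $m$ is an integer.
\end{proof}

\subsection{Minimality}\label{SubsecMin}

Let $z$ be a balanced chain, and let $\Psi$ be a primitive of $\psi$. For a finitely supported signed measure $\sigma$ of total mass zero, put
\[
D(\sigma)=-\int\Psi\,d\sigma-\frac12\iint\phi(|t-t'|)\,d\sigma(t)\,d\sigma(t').
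\]

\begin{lemma}\label{LemMin}
Let $x$ be a chain with $x_i=z_i$ for all but finitely many $i$, and let $\sigma=\sum_i\e_i(\delta_{x_i}-\delta_{z_i})$. Then $D(\sigma)\ge0$.
\end{lemma}
\begin{proof}
Let $\Psi^K(t)=\sum_{|k|\le K}\e_k\phi(|t-z_k|)$, which is a primitive of $\psi^{-K,K}$. For large $K$,
\[
E^K(x)-E^K(z)=-\int\Psi^K d\sigma-\frac12\iint\phi(|t-t'|)\,d\sigma\,d\sigma .
\]
By convexity and the balance condition, this is at least
\[
-\sum_i\e_iS_i^{-K,K}(z)\,(x_i-z_i)=-S_0^{-K,K}(z)\int t\,d\sigma+o(1).
\]
Since $\sigma$ has mass zero, $\int(\Psi^K-S_0^{-K,K}t)\,d\sigma\to\int\Psi\,d\sigma$. The lemma follows.
\end{proof}

\section{Bounds on the rod lengths}\label{SecBounds}

Lemma \ref{LemMin} allows us to delete two points in one place and insert two points in another. Exchange arguments of this type are familiar for Riesz gases; see \cite{Le}. In \S\ref{SubsecShort} they control the shorter of any two adjacent rods. In \S\ref{SubsecLong} we add a conservation law and control all rods. The chain $z$ is balanced throughout.

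\subsection{The shorter of two adjacent rods}\label{SubsecShort}

Put $h_i=\min\{\ell_{i-1},\ell_i\}$. The alternating series estimate gives
\begin{equation}\label{EqAlt}
0\le-\e_i\psi_i'(t)\le\frac1{t-z_{i-1}}+\frac1{z_{i+1}-t}\qquad\text{on }(z_{i-1},z_{i+1}).
\end{equation}
On the rod $I_j$ we may also write
\begin{equation}\label{EqOmega}
\e_j\psi(t)=\log(t-z_j)+\log(z_{j+1}-t)+\omega_j(t).
\end{equation}
The balance condition and the alternating series estimate give
\begin{equation}\label{EqOmega2}
\omega_j(z_j)=\omega_j(z_{j+1})=-\log\ell_j,\qquad -\frac1{\ell_{j-1}}\le\omega_j'\le\frac1{\ell_{j+1}} .
\end{equation}

For an interval $J=[t_0,t_1]\subset I_j$, let $\sigma_J=-\e_j(\delta_{t_0}-\delta_{t_1})$. This measure reverses the color of $J$, and
\begin{equation}\label{EqFlip}
D(\sigma_J)=\phi(|J|)-\int_J\e_j\psi\,dt .
\end{equation}
If $J=I_j$ it deletes two points of the chain. If $J$ lies in the interior of $I_j$ it inserts two.

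\begin{lemma}[The cost of a deletion]\label{LemDel}
If $I_j$ is the shorter of the two rods at $z_k$, then $D(\sigma_{I_j})\le\frac32h_k$.
\end{lemma}
\begin{proof}
Write $\ell=\ell_j=h_k$. One of $\ell_{j\pm1}$ is at least $\ell$. Integrating (\ref{EqOmega2}) from the corresponding endpoint gives $\int_{I_j}\omega_j\ge-\ell\log\ell-\ell/2$. By (\ref{EqOmega}) and (\ref{EqFlip}),
\[
D(\sigma_{I_j})=-\phi(\ell)-\int_{I_j}\omega_j\le\tfrac32\ell.\qedhere
\]
\end{proof}

\begin{lemma}[The gain from a splitting]\label{LemSplit}
Let $s=h_i/4$ and let $\sigma_i=\e_i(\delta_{z_i-s}-2\delta_{z_i}+\delta_{z_i+s})$, which replaces $z_i$ by three points. Then $D(\sigma_i)\le-h_i/6$.
\end{lemma}
\begin{proof}
Near $z_i$ we have $\Psi=\e_i\phi(|t-z_i|)+\Psi_i$ with $\Psi_i'=\psi_i$. By (\ref{EqAlt}),
\[
-\int\Psi\,d\sigma_i\le-2\phi(s)+\frac{2s^2}{h_i-s}.
\]
The quadratic term of $D(\sigma_i)$ is $4\phi(s)-\phi(2s)$. Since $2\phi(s)-\phi(2s)=-2s\log2$, we obtain $D(\sigma_i)\le(\frac16-\frac12\log2)h_i\le-h_i/6$.
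\end{proof}

To combine two such moves, suppose $\sigma$ and $\sigma'$ are the derivatives of functions bounded by one and supported in disjoint intervals $J$ and $J'$. Since $\phi''(s)=1/s$, two integrations by parts give
\begin{equation}\label{EqInter}
|D(\sigma+\sigma')-D(\sigma)-D(\sigma')|\le\frac{|J|\,|J'|}{\operatorname{dist}(J,J')}.
\end{equation}

\begin{proposition}[A Harnack inequality]\label{PropHarnack}
For all $i$ and $k$ we have $h_i\le169\,h_k$.
\end{proposition}
\begin{proof}
First let $|i-k|\ge2$. Split $z_i$, and delete the shorter rod at $z_k$. The number of points is unchanged and their signs still alternate, so Lemma \ref{LemMin} applies. The two intervals involved have lengths $2s$ and $h_k$, and their distance is at least $3s$. Hence
\[
0\le-\tfrac16h_i+\tfrac32h_k+\tfrac23h_k ,
\]
that is, $h_i\le13h_k$. For general $i$ and $k$, compare both with a distant index.
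\end{proof}

The balance condition is invariant under dilations, because $\sum_{k\ne i}\e_k\sgn(i-k)=\frac12(\e_p-\e_q)$ does not depend on $i$. So from now on we assume
\begin{equation}\label{EqNorm}
1\le h_i\le169\quad\text{for all }i .
\end{equation}

\subsection{All rods}\label{SubsecLong}

\begin{lemma}\label{LemPBounded}
The function $P(1,\cdot)$ is bounded on $\R$.
\end{lemma}
\begin{proof}
Call $t$ {\it central} if its distance from every $z_k$ is at least $1/2$. We first bound $\psi$ at a central point $t\in I_j$.

Suppose $t$ is in the left half of $I_j$, and put $d=t-z_j$. Integrating (\ref{EqAlt}) from $z_j$, where $\psi_j=0$, gives
\[
\e_j\psi(t)\ge\log\frac{d\,\ell_{j-1}}{2(d+\ell_{j-1})}\ge-\log6 .
\]
The right half is symmetric. For an upper bound, reverse the color of $J=[t-\frac14,t+\frac14]$ and delete the shorter rod at some distant $z_k$. Lemmas \ref{LemMin} and \ref{LemDel}, with (\ref{EqFlip}), (\ref{EqInter}) and (\ref{EqNorm}), give $\int_J\e_j\psi\le C$. The alternating series estimate gives $|\psi'|\le8$ on $J$, so $\e_j\psi(t)\le C$.

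At a central point, $\psi(t)$ differs from
\[
\int_B\left(\frac{\mathbf 1_{\{|t-y|>1/2\}}}{|t-y|}-\frac1{\sqrt{1+y^2}}\right)dy
\]
by a constant that depends only on the color of $t$. This integral differs from $P(1,t)$ by a bounded amount. Finally $|P_z(1,\cdot)|\le2$, and every point is within $1/2$ of a central point.
\end{proof}

\begin{proposition}\label{PropBounds}
There is a constant $\Lambda$ with $1\le\ell_j\le\Lambda$ for all $j$.
\end{proposition}
\begin{proof}
Shifting the index by one exchanges the colors and preserves the balance condition. So it is enough to bound the white rods. Suppose their lengths are unbounded.

\smallskip
\underline{\it Step I}: {\it The black set has bounded potential.}
For $b\in\R$, the function $P(\rho,z+b)-P(\rho,z)$ is harmonic for $\rho>0$ and is at most $2|b|/\rho$ in absolute value. Apply the maximum principle on $\{1\le\rho\le R\}$, using a small multiple of the harmonic function $z^2-\frac12\rho^2+R^2$ to control large $|z|$, and let $R\to\infty$. We find that for $\rho\ge1$ the oscillation of $P(\rho,\cdot)$ is at most that of $P(1,\cdot)$. By Lemma \ref{LemPBounded}, the oscillation of
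\[
P(1,z)-P(\rho,z)=\int_B\left(\frac1{\sqrt{1+(z-y)^2}}-\frac1{\sqrt{\rho^2+(z-y)^2}}\right)dy
\]
is bounded independently of $\rho$. For fixed $\rho$, this function tends to zero along the midpoints of longer and longer white rods. So it is bounded independently of $\rho$ and $z$. Letting $\rho\to\infty$,
\begin{equation}\label{EqFinitePot}
\int_B\frac{dy}{\sqrt{1+(z-y)^2}}\le C\qquad\text{for all }z .
\end{equation}
Taking $z=0$ and using dominated convergence, we also get $|B\cap[-R,R]|=o(R)$.

\smallskip
\underline{\it Step II}: {\it The force across a white rod is a positive constant.}
For $t\notin B$ let
\[
F(t)=\iint_{y,y'\in B,\ y<t<y'}\frac{dy\,dy'}{(y'-y)^2}.
\]
This is positive, and it is finite by (\ref{EqFinitePot}) because $(y'-y)^2\ge4(t-y)(y'-t)$. It is constant on each white rod. When $t$ crosses a black rod $I_j$, it changes by
\[
\int_{I_j}\int_{B\setminus I_j}\frac{\sgn(y-t)}{(y-t)^2}\,dy\,dt=\int_{I_j}\omega_j'\,dt,
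\]
which is zero by (\ref{EqOmega2}). So $F$ is a constant $F_0>0$.

\smallskip
\underline{\it Step III}: {\it The force has average zero.}
Integrate $F$ over $[-R,R]\setminus B$. A pair $y<y'$ contributes only if the two points lie in different rods, so that $y'-y\ge1$. Its weight is then at most $|[y,y']\cap[-R,R]|/(y'-y)^2$. By (\ref{EqFinitePot}), the pairs with a point in $[-R,R]$ contribute at most $C|B\cap[-R,R]|=o(R)$. The pairs with $y<-R$ and $y'>R$ contribute at most
\[
2R\left(\int_{B\setminus[-R,R]}\frac{dy}{|y|}\right)^2=o(R).
\]
No other pairs contribute. Thus $(2R-o(R))F_0=o(R)$, which is a contradiction.
\end{proof}

\section{The classification}\label{SecClass}

Let $z$ be a balanced chain, and put
\[
a_i=z_{i+2}-z_i=\ell_i+\ell_{i+1},\qquad z^t=z+ta\quad(0\le t\le1).
\]
Each $z^t$ is a chain with rod lengths in $[1,\Lambda]$, and $z^1$ is the shift of $z$ by two indices. In \S\ref{SubsecShift} we show that cutoffs of $a$ are almost null for the Hessian. In \S\ref{SubsecSG} we show that only constants have this property.

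\subsection{Comparison with the shifted chain}\label{SubsecShift}

Let $\eta_i=\eta_i^N$ equal $1$ for $|i|\le N$, equal $0$ for $|i|\ge2N$, and be linear in between.

\begin{lemma}\label{LemCacc}
For each $N\ge2$ there is an even $K_N>2N$ with
\[
\int_0^1Q^{K_N}_{z^t}(\eta^Na)\,dt\le C\,\frac{\log N}N .
\]
\end{lemma}
\begin{proof}
For $i\ne k$ let $G_{ik}=\int_0^1|z_i^t-z_k^t|^{-1}dt$. Differentiating (\ref{EqS}) along $z^t$ gives
\[
\sum_{|k|\le K,\ k\ne i}\e_kG_{ik}(a_i-a_k)=S_{i+2}^{-K+2,K+2}(z)-S_i^{-K,K}(z).
\]
For fixed $i$ this tends to zero as $K\to\infty$. Indeed $S_{i+2}^{-K,K}-S_i^{-K,K}\to0$ by the balance condition, and moving the window by two indices changes $S_{i+2}$ by $O(1/K)$ since the rods are bounded.

Now insert the identity
\[
(\eta_ia_i-\eta_ka_k)^2=(a_i-a_k)(\eta_i^2a_i-\eta_k^2a_k)+a_ia_k(\eta_i-\eta_k)^2
\]
into (\ref{EqQ}) and integrate in $t$. The first term contributes a fixed finite linear combination of the sums just considered. So for fixed $N$, as $K\to\infty$,
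\begin{equation}\label{EqCacc}
\int_0^1Q^K_{z^t}(\eta a)\,dt=o(1)-\frac12\sum_{|i|,|k|\le K}\e_ia_i\,\e_ka_k\,A_{ik},
\end{equation}
where $A_{ik}=G_{ik}(\eta_i-\eta_k)^2$ and $A_{ii}=0$.

We have $\e_ia_i=b_{i+1}-b_i$ with $b_i=-\e_i\ell_i$ bounded. Sum by parts in both indices. The boundary terms are $O(N/(K-2N))$, so the sum in (\ref{EqCacc}) is at most
\[
o(1)+\Lambda^2\sum_{i,k}|A_{i+1,k+1}-A_{i+1,k}-A_{i,k+1}+A_{ik}|
\]
in absolute value. A term of this last sum vanishes unless $|i|\le2N$ or $|k|\le2N$.

Put $d=|i-k|$. For $d\le1$ the term is at most $C/N^2$. For $d\ge2$, the array $G$, its first differences and its mixed difference are $O(d^{-1})$, $O(d^{-2})$ and $O(d^{-3})$. The array $(\eta_i-\eta_k)^2$ is $O(\min\{d/N,1\}^2)$, and its first differences are $O(N^{-1}\min\{d/N,1\})$. Its mixed difference is $O(N^{-2})$ and vanishes for $d>4N$. By the product rule, the term is at most $C\min\{N^{-2}d^{-1},N^{-1}d^{-2}\}$. Summing over $d$, and over the $O(N)$ values of the restricted index, gives $C\log N/N$. Now take $K_N$ large.
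\end{proof}

The integrands in Lemma \ref{LemCacc} are non-negative. By Fatou's lemma there is a $t$ such that, with $x=z^t$ and $u^N=\eta^Na$,
\begin{equation}\label{EqNull}
Q_x^{K_N}(u^N)\to0\quad\text{along a sequence }N\to\infty .
\end{equation}

\subsection{Rigidity of null directions}\label{SubsecSG}

We think of the points $x_i$ as moving with velocities $-a_i$. Their {\it trajectories} are the lines $T_i=\{\xi=x_i-\lambda a_i\}$ in the $(\lambda,\xi)$-plane. Since $a$ is bounded, a compact set meets only finitely many trajectories. A {\it collision} is a point that lies on at least two of them. No collision has $\lambda=0$.

\begin{lemma}\label{LemTriple}
The number of trajectories through a collision is odd. When they are ordered by the value of $a_i$, their signs $\e_i$ alternate.
\end{lemma}
\begin{proof}
Let $i_1<\dots<i_n$ index the trajectories through $(\lambda,\xi)$. Since $a_i=(x_i-\xi)/\lambda$ for these indices, this is their order by $a_i$ or its reverse. They are exactly the indices for which the line $y=a_i-sx_i$ passes through $(s_0,y_0)=(1/\lambda,-\xi/\lambda)$.

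Now $s_0\ne0$, the $u^N$ are uniformly bounded, and $|x_k|\to\infty$. So there is a disk about $(s_0,y_0)$ that, for all large $N$, meets only these $n$ of the lines $y=u_k^N-sx_k$. They cut the disk into $2n$ sectors that do not depend on $N$. The function $m$ of Proposition \ref{PropHess} is constant on each sector. Since $m(m-1)\ge2$ unless $m\in\{0,1\}$, (\ref{EqCrofton}) and (\ref{EqNull}) show that for some large $N$ we have $m\in\{0,1\}$ on every sector.

Going once clockwise around the disk from its top, the jumps of $m$ are
\[
\e_{i_1},\dots,\e_{i_n},-\e_{i_1},\dots,-\e_{i_n}.
\]
These must alternate. So the $\e_{i_j}$ alternate and $\e_{i_n}=\e_{i_1}$, which makes $n$ odd.
\end{proof}

In particular a third trajectory passes through every collision. For finitely many lines this situation is governed by the Sylvester--Gallai theorem, and Step I below is the classical descent proof of that theorem; see \cite{BoM}. For infinitely many lines an exceptional configuration appears, which Step III excludes.

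\begin{proof}[Proof of Theorem \ref{ThmChain}]
Suppose $a$ is not constant, so that there is a collision $O$.

\smallskip
\underline{\it Step I}: {\it No triangle of trajectories is entered at a vertex by another trajectory.}
Otherwise that trajectory meets the opposite side at an interior point, and cuts the triangle into two triangles. A third trajectory passes through this point, and enters one of the two smaller triangles at a vertex. Repeating the argument gives infinitely many nested triangles. This is impossible, since only finitely many trajectories meet the original one.

\smallskip
\underline{\it Step II}: {\it The sequence $a$ takes three values.}
A trajectory that misses $O$ cannot meet three trajectories through $O$, since the middle one would contradict Step I. Such trajectories exist, and each is parallel to at most one trajectory through $O$. So exactly three pass through $O$, and every other trajectory is parallel to one of them. Thus $a$ takes exactly three values $v_1<v_2<v_3$, all positive.

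Trajectories with different values always collide, and each collision involves one trajectory of each value. By Lemma \ref{LemTriple}, the sign of any $v_2$-trajectory is opposite to the sign of every $v_1$- and $v_3$-trajectory. So $a_i=v_2$ for all $i$ of one parity, and $a_i\in\{v_1,v_3\}$ for all $i$ of the other parity.

\smallskip
\underline{\it Step III}: {\it This configuration has large energy.}
Let $n_1$ and $n_3$ count the indices $|i|\le N$ with $a_i=v_1$ and $a_i=v_3$. Then $n_1+n_3\ge N$. The sum $\sum_{|i|\le N}\e_ia_i$ telescopes and is bounded, so $n_3(v_3-v_2)-n_1(v_2-v_1)=O(1)$. Hence $n_3\ge cN$ for some $c>0$ and all large $N$.

Let $y$ lie in the middle third of $(v_2,v_3)$, and let $|s|\le\delta/N$. Here $\delta>0$ is independent of $N$, and so small that $|sx_i|<(v_3-v_2)/3$ for $|i|\le2N$. Consider the indices with $u_i^N-sx_i>y$. Those with $|i|\le2N$ all have $a_i=v_3$, because $u^N\le a$. So they have a common sign, and there are at least $n_3$ of them. Those with $|i|>2N$ have $u_i^N=0$ and form a block of consecutive indices, so they contribute at most one to $|m|$.

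Therefore $|m|\ge cN-1$ on a region of area $2\delta(v_3-v_2)/(3N)$. By (\ref{EqCrofton}), $Q_x^{K_N}(u^N)\to\infty$. This contradicts (\ref{EqNull}).
\end{proof}

\subsection{Classification of the metrics}\label{SubsecProofs}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Hypotheses (A)--(C) pass to the universal cover. By Proposition \ref{PropRed}, the cover is flat, is Schwarzschild, or is determined by a balanced chain. In the last case Theorem \ref{ThmChain} shows that $B$ is a translate of the set (\ref{EqMKN}), with $L=z_2-z_0$ and $\alpha=\ell_0/L$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorBH}]
We may assume $N$ is simply connected. Let $\kappa$ be the common surface gravity. Form $M$ from $N\times S^1$ by collapsing the circles over $\partial N$, and give it the metric $\kappa^{-2}V^2d\tau^2+g_N$, where $\tau$ has period $2\pi$. The cone angle along every horizon is $2\pi$, so this metric is smooth. It is complete and Ricci-flat, and $M$ is simply connected. The field $X=\partial_\tau$ and the given Killing field satisfy (B) and (C), and $N$ is the quotient of $M$ by the flow of $X$.

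If $M$ is flat, $X$ is a rotation about a plane and $N$ is a half-space. Otherwise $X$ is one of the two fields of Lemma \ref{LemDiag}. For Schwarzschild, the two choices give the exterior and its double Wick rotation. For an MKN metric, either choice gives an MKN array.
\end{proof}

\section{Examples}\label{SecExamples}

\subsection{The three models}

For $B=(-\infty,0]$, condition (\ref{EqCorner}) gives $e^{2U}=r+z$, and the metric is flat. For an interval of length $\ell$, let $r_\pm$ be the distances to its endpoints. Then
\[
e^{2U}=2\ell\;\frac{r_++r_--\ell}{r_++r_-+\ell},
\]
which is the Schwarzschild metric of mass $\sqrt{\ell/8}$.

For the set (\ref{EqMKN}), reflections in the midpoints of the rods permute the $z_i$ transitively, so the chain is balanced. As $\rho\to\infty$ we have $U=\alpha\log\rho+O(1)$ and $\nu=(\alpha^2-\alpha)\log\rho+O(1)$, and the metric is complete and asymptotically Kasner \cite{KWY} \cite{KRWY}. Changing $L$ rescales the metric, and exchanging $X$ and $Y$ replaces $\alpha$ by $1-\alpha$.

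\subsection{Necessity of the hypotheses}\label{SubsecSharp}

The Anderson--Kronheimer--LeBrun metrics \cite{AKL} with collinear centers satisfy (A) and (B). Their centers may be placed at any distinct points $z_i$ with $\sum(1+|z_i|)^{-1}<\infty$. So without (C), neither periodicity nor finiteness of the number of parameters survives.

The hypothesis on surface gravities in Corollary \ref{CorBH} is also needed. Take a chain whose white rods all have the same length, and whose black rods alternate between two different lengths. By (\ref{EqQuad}), $\nu+U$ is constant on each white rod and invariant under reflection in the midpoint of each black rod. So it can be made to vanish on all the white rods, and the axis has no conical singularities. This gives a periodic static vacuum exterior of the kind considered in \cite{RP}, with black holes of two sizes. By Corollary \ref{CorBH}, their temperatures are different.

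\end{document}
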